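\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spontaneous stochasticity of Navier--Stokes equations]{Spontaneous stochasticity in the inviscid limit of stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

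\begin{abstract}
We prove that solutions of the Navier--Stokes equations with additive noise can remain random when the noise and the viscosity vanish together. There is no deterministic force. The initial condition is fixed and deterministic, and it belongs to $C^\alpha\cap W^{1,p}(\T^2)$ for all $\alpha<1$, $p<\infty$. Consider any smooth noise whose strain does not vanish at one distinguished point, with intensity $\eps\to0$ and viscosity $0<\nu\le\eps$. Then every limit law is an atomless measure on energy conserving solutions of the unforced Euler equations, on every time interval. Without noise, the same inviscid limit is a steady flow. The result extends to three dimensional Leray--Hopf solutions driven by planar noise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

No fluid is perfectly isolated. As long as the equations of motion are well posed, this is harmless on bounded time intervals, because small disturbances have small effects. Lorenz \cite{Lo69} argued that at infinite Reynolds number the situation can be different. An error at a very small scale contaminates the next larger scale, and the times needed for these steps may be summable. Then no reduction of the disturbance postpones the loss of predictability, and the flow stays random after the source of randomness is removed. This is known as the real butterfly effect \cite{PDS14}, or as Eulerian \emph{spontaneous stochasticity}.

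Much has since been learned about non-uniqueness. Following Buckmaster and Vicol \cite{BV19}, Hofmanov\'a, Zhu and Zhu \cite{HZZ} proved that noise does not restore uniqueness in law for weak solutions of the three dimensional Navier--Stokes system. One of their motivations was to find a probabilistic description of the deterministic equations beyond the loss of uniqueness. A non-uniqueness theorem, however, only says that several solutions exist. It does not say that a slightly perturbed viscous fluid chooses among them at random: the perturbed flows could still converge to one of them. To exclude this, one cannot design the solutions. One has to follow those which the noise actually produces.

In the present paper, we do so for the system
\begin{equation}\label{ns}
\begin{aligned}
du+\dv(u\otimes u)\,dt+\nabla P\,dt&=\nu\Delta u\,dt+\eps\,dB,\\
\dv u=0,\qquad u(0)&=u_0,
\end{aligned}
\end{equation}
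on $\T^2=\R^2/(2\pi\mathbb Z)^2$. Here $B$ is a Wiener process with values in the mean zero, divergence free fields of class $H^5$. For $\nu>0$ there is a unique global probabilistically strong solution $u^{\nu,\eps}$, see \cite{KS12}. Our only further assumption is that
\begin{equation}\label{nd}
\text{the symmetric part of }\nabla B(1)\text{ at }x=0\text{ is not almost surely zero.}
\end{equation}
Every nonzero spatially homogeneous noise satisfies \eqref{nd}. So does the rank one noise $(\sin x_2,0)\beta(t)$.

\subsection{Main results}

\subsubsection{Randomness in the limit}

\begin{thm}\label{main}
There exists a steady solution $u_0$ of the Euler equations on $\T^2$, smooth away from the origin and belonging to $C^\alpha\cap W^{1,p}$ for all $\alpha<1$ and $p<\infty$, with the following property. Let $B$ satisfy \eqref{nd}. For all $T>0$ and $\kappa>0$ there are $t\in(0,T)$ and $\varrho>0$ such that
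\begin{equation}\label{unpred}
\limsup_{\eps\to0}\ \sup_{0<\nu\le\eps}\ \sup_{v\in L^2}\ \bP\big(\|u^{\nu,\eps}(t)-v\|_{L^2}\le\varrho\big)\le\kappa .
\end{equation}
\end{thm}

Thus no deterministic forecast $v$, even one that depends on $\nu$ and $\eps$, achieves a fixed accuracy with appreciable probability. In particular, the variance of $u^{\nu,\eps}(t)$ stays bounded away from zero. The range of parameters includes the fluctuation--dissipation scaling $\eps=\sqrt\nu$.

\begin{thm}\label{limit}
Let $u_0$ and $B$ be as above, and let $T>0$, $\eps_i\to0$, $0<\nu_i\le\eps_i$. The laws of $u^{\nu_i,\eps_i}$ are tight on $C([0,T];L^2)$. Every limit point has no atoms. It is concentrated on energy conserving weak solutions of the unforced Euler equations with initial condition $u_0$ and with vorticity in $L^\infty(0,T;L^p)$ for all $p<\infty$.
\end{thm}

The value $p=\infty$ cannot be reached, since the limit would then be the unique solution of Yudovich \cite{Yu63}.

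\subsubsection{Absent or very weak noise}
The randomness is triggered by the noise. Viscosity alone selects the steady state.

\begin{prp}\label{det}
There is $N>0$ such that, if $\nu\to0$ and $0\le\eps\le\exp(-|\log\nu|^{N+1})$, then $u^{\nu,\eps}\to u_0$ in $C([0,T];L^2)$ almost surely, for every $T>0$.
\end{prp}

\subsubsection{Three dimensions}
Regard $u_0$ and $B$ as fields on $\T^3$ which do not depend on $x_3$ and have zero third component. The planar solution is pathwise bounded on bounded time intervals. By weak--strong uniqueness, applied after subtracting the stochastic convolution, it is the only Leray--Hopf solution. This gives the following.

\begin{cor}
For these data, Theorems \ref{main} and \ref{limit} hold for the Leray--Hopf solutions of \eqref{ns} on $\T^3$.
\end{cor}

\begin{rem}
Three things are not proved. The datum is constructed for the purpose, and we say nothing about generic rough data or the flat vortex sheet. We show that all limit laws are random, but not that there is only one. Finally, the mechanism is planar, and noise depending on $x_3$ is not treated.
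\end{rem}

The datum is a row of disjoint unstable vortices, which become smaller and faster towards the origin. The noise seeds the instability of one of them, whose index $n$ tends to infinity as $\eps\to0$. When a vortex deforms, its far field seeds the next larger one. We show that the \emph{orientation} of the deformation is passed along the row with summable errors, so that a random angle created at step $n$ survives at every fixed scale.

The main difficulty is that each instability saturates, after which the flow near that vortex is unknown. Its later far field might cancel the seed already delivered. However, the seed is a Laplace transform of the far field, so late times are exponentially discounted. The remaining part is the Laplace transform of a function attached to a single ancient Euler solution. This transform is holomorphic, and we choose the ratio of successive time scales so as to avoid its zeros.

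\subsection{Further relevant literature}

Spontaneous stochasticity of velocity fields is supported by simulations of shear layers \cite{TBM20} and of shell models with thermal noise \cite{BMEG24}. It has been proved for model dynamical systems \cite{DMR24,MR23}. For particle trajectories in a given rough field it goes back to \cite{BB82,BGK98}. We know of no earlier proof for the velocity field of the Navier--Stokes equations.

The closest rigorous result known to us is that of Albritton, Colombo and Mescolini \cite{ACM25}. They study the inviscid limit around Vishik's unstable vortex \cite{Vi18}, which is maintained by a singular force. They show that perturbations of the datum of a critical size lead to non-radial limits. Here there is no force, and the perturbation is neither designed nor tuned in size.

At fixed viscosity, Leray--Hopf solutions in three dimensions are non-unique with a force \cite{ABC22}, with a force and noise \cite{BJLZ23,HZZ23}, and without a force \cite{HWY25,HQSZ26}. These theorems construct particular solutions and do not concern the zero-noise limit.

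Several ingredients of our proof are borrowed. Lacunary data which pass a signal from small to large scales appear in \cite{CP25}, and a cascade construction is used in \cite{HQSZ26}. Our vortex is a smoothing of the shielded vortex of Flierl \cite{Fl88}; piecewise constant profiles were smoothed for a similar purpose in \cite{CFMS25}. The two-norm bootstrap of Section \ref{s:one} follows \cite{BGS02,Li04}, and the ancient solution is built by the method of Grenier \cite{Gr00}. We also use the symmetrized nonlinearity of Delort and Schochet \cite{Sc95}.

\subsection{Organization of the paper}
Section \ref{s:not} fixes the notation and defines $u_0$. In Section \ref{s:prob} we state the main iteration and deduce the results above from it. Section \ref{s:one} treats one vortex in a weak external field. The main iteration is proved in Section \ref{s:it}, and the vortex is constructed in Appendix \ref{s:A}.

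\section{Notations}\label{s:not}

\subsection{Function spaces and kernels}
We identify $x\in\R^2$ with $z=x_1+ix_2=\rho e^{i\theta}$. Let $K(x)=x^\perp/(2\pi|x|^2)$ be the Biot--Savart kernel and $K_\T$ its periodic version. The difference $K_\T-K$ is harmonic for $|x|<2\pi$. For functions on $\R^2$ we write
\[
\langle w,\varphi\rangle=\int w\varphi\,dx,\qquad \|w\|=\|w\|_{L^1}+\|w\|_{L^\infty},\qquad |w|_*=\sup_{\|\varphi\|_{C^2_b}\le1}|\langle w,\varphi\rangle| .
\]
The complex strain of a divergence free field $h$ is $S[h]=\partial_z(h_1-ih_2)$. It vanishes exactly when $\nabla h$ is antisymmetric. We use the quadratic forms
\[
\cQ_\varphi(\omega)=\int\omega\,(K*\omega)\cdot\nabla\varphi
=\frac12\iint\omega(x)\omega(y)K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,dx\,dy
\]
and $J=\cQ_{z^2}$. They vanish on radial functions, and the kernel of $\cQ_\varphi$ is bounded by $C\sup|\nabla^2\varphi|$. If $v=K*\omega\in L^2$, an integration by parts shows that $J(\omega)$ is a constant multiple of $\int(v_1+iv_2)^2$. So $J$ is a bounded quadratic form both of $\omega\in L^1$ and of $v\in L^2$.

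\subsection{The vortex}
For a radial vorticity $\zeta$ with velocity $V=K*\zeta$, the linearized Euler operator and its transpose are
\[
Lw=-V\cdot\nabla w-(K*w)\cdot\nabla\zeta,\qquad L^*\varphi=V\cdot\nabla\varphi+\Delta^{-1}(\nabla^\perp\varphi\cdot\nabla\zeta).
\]
The next result is proved in Appendix \ref{s:A}.

\begin{prp}\label{vortex}
There is a smooth radial $\zeta$, with $V$ supported in $\{|x|<2\}$, and a number $\lambda\notin\R$ with $\sigma:=\re\lambda>0$, for which the following holds. There are a smooth $f$ supported in $\{|x|<2\}$ and $\chi\in C^2_b$ with $Lf=\lambda f$ and $\langle f,\chi\rangle=1$. Both $f$ and $\bar\chi$ are radial functions times $e^{2i\theta}$. Moreover:
\begin{itemize}
\item[(V1)] For $\tau\ge0$,
$\big\|e^{\tau L^*}\varphi-e^{\lambda\tau}\langle f,\varphi\rangle\chi-e^{\bar\lambda\tau}\langle\bar f,\varphi\rangle\bar\chi\big\|_{C^2_b}\lesssim e^{\sigma\tau/4}\|\varphi\|_{C^2_b}$.
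\item[(V2)] $\langle f,\bar z^2\rangle\ne0$. There is $\gamma\ne0$ such that $-\langle h\cdot\nabla\zeta,\chi\rangle=\gamma S[h]$ for every affine divergence free field $h$.
\item[(V3)] There is a compactly supported classical solution $\Omega(\tau)$, $\tau\in\R$, of the Euler vorticity equation with $\int\Omega=0$. For $\tau\le0$ its support stays in a fixed disc and
$\|\Omega(\tau)-\zeta-2\re(e^{\lambda\tau}f)\|_{C^2}\lesssim e^{2\sigma\tau}$.
For $\tau\ge0$ we have $\|\nabla K*\Omega(\tau)\|_{L^\infty}\le Ce^{C\tau}$.
\end{itemize}
\end{prp}

Put $j(\tau)=J(\Omega(\tau))=\frac d{d\tau}\langle\Omega,z^2\rangle$. Then $|j(\tau)|\lesssim\min(1,e^{\sigma\tau})$. Also $j\not\equiv0$, because $\langle\Omega,z^2\rangle=e^{\bar\lambda\tau}\langle\bar f,z^2\rangle+O(e^{2\sigma\tau})$ as $\tau\to-\infty$. Hence
\[
\hat\jmath(s)=\int_\R e^{-s\tau}j(\tau)\,d\tau
\]
is holomorphic and not identically zero in $0<\re s<\sigma$, and its zeros there are isolated. Let $C_0$ be such that $\|(K*w)\cdot\nabla e^{s\Delta}\zeta\|\le C_0\|w\|$ for all $s\ge0$. We fix $r$ with
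\begin{equation}\label{r}
r\ge10^4,\qquad r\ge1200\,C_0/\sigma,\qquad \hat\jmath(\lambda/r)\ne0 .
\end{equation}

Every complex number $A\ne0$ can be written uniquely as
\[
A=e^{-\lambda\tau_A+i\vartheta(A)},\qquad \tau_A\in\R,\quad \vartheta(A)\in\R/2\pi\mathbb Z .
\]
We call $\vartheta(A)$ the \emph{angle} of $A$, and we set $\Phi(A)=e^{-\lambda\tau_A/r-i\vartheta(A)}$. Then $\vartheta$ and $\Phi$ are smooth homomorphisms on the multiplicative group, $|\Phi(A)|=|A|^{1/r}$, and $\vartheta(\Phi(A))=-\vartheta(A)$. The Euler solution $\Omega^A(\tau,y)=\Omega(\tau-\tau_A,e^{i\vartheta(A)/2}y)$ satisfies
\begin{equation}\label{OA}
\Omega^A=\zeta+2\re(Ae^{\lambda\tau}f)+O(|A|^2e^{2\sigma\tau})\ \ (\tau\le\tau_A),\qquad
\int_\R e^{-\lambda\tau/r}J(\Omega^A)\,d\tau=\hat\jmath(\lambda/r)\,\Phi(A).
\end{equation}

\subsection{The initial condition}
For $k\ge1$ let
\[
\ell_k=e^{-10^k},\quad M_k=r^k,\quad d_k=2^{-k},\quad x_k=(d_k,0),\quad T_k=\frac{60\cdot10^k}{\sigma M_k},\quad t_k=\frac{T_k}2 .
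\]
Note that $\ell_{k+1}=\ell_k^{10}$, and that $C^k\le\ell_k^{-\eta}$ for large $k$, whatever $C,\eta>0$. We define
\[
u_0=\sum_{k\ge1}V_k,\qquad V_k(x)=M_k\ell_k\,V\Big(\frac{x-x_k}{\ell_k}\Big).
\]
The summands are steady Euler flows with disjoint supports. The series converges in $C^\alpha\cap W^{1,p}$ for all $\alpha<1$, $p<\infty$. So $u_0$ has the properties listed in Theorem \ref{main}. Implicit constants may depend on $\zeta$ and $r$, but never on $k$, $\nu$, $\eps$.

\section{Spontaneous stochasticity}\label{s:prob}

\subsection{Decomposition of the vorticity}
Write $u=u^{\nu,\eps}$. Let $\omega_j$ be the solution on $\R^2$ of the linear equation
\[
\partial_t\omega_j+u\cdot\nabla\omega_j=\nu\Delta\omega_j,\qquad \omega_j(0)=\curl V_j ,
\]
and put $u_j=K_\T*\omega_j$. Let $\omega_*$ solve the same equation on $\T^2$ with zero datum and with the noise $\eps\,d\curl B$, and let $u_*$ be its velocity. By linearity, $u=u_*+\sum_ju_j$.

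The $L^1$ and $L^\infty$ norms of $\omega_j$ and of its periodization do not increase. Hence
\begin{equation}\label{uj}
\|u_j\|_{L^\infty}+\|K*\omega_j\|_{L^\infty}\lesssim M_j\ell_j .
\end{equation}
Let $\Xi_T=\sup_{t\le T}\|B(t)\|_{C^3}$. The function $\omega_*-\eps\curl B$ solves the linear equation with the source $\eps(\nu\Delta-u\cdot\nabla)\curl B$. If $\eps\Xi_T$ is small in terms of $T$, the maximum principle and \eqref{uj} therefore give, for $t\le T$,
\begin{equation}\label{apriori}
\|u(t)\|_{L^\infty}\lesssim1,\qquad \|\omega_*(t)-\eps\curl B(t)\|_{L^\infty}\lesssim\eps\,\Xi_T\,t .
\end{equation}

\subsection{The main iteration}
Let $\eps$ be small and $0<\nu\le\eps$. Define $n=n(\eps)$ by
\begin{equation}\label{n}
\ell_{n+1}^{7/2}\le\eps<\ell_n^{7/2}.
\end{equation}
We work on the event $\{\Xi_1\le n\}$, whose probability tends to one. A complex number $A$ is called \emph{$k$-admissible} if
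\[
(\eps n+\ell_{k+1}^4)\,\ell_k^{1/10}\le|A|\le\ell_k^3 .
\]
In particular, $|A|\ge\ell_k^{41}$. With $\gamma$ from (V2), we introduce the Gaussian variables
\[
Z_k=\gamma M_k^{3/2}\int_0^{T_k}e^{-\lambda M_kt}\,S[B(t)](x_k)\,dt .
\]
The number $A_k$ below is the amplitude with which the instability of the $k$-th vortex is seeded.

\begin{prp}[Main iteration]\label{iter}
There are constants $q\in(0,1)$, $c_*\ne0$, $C$, $k_1$ and bounded linear functionals $\cO_k$ on $L^2$, all independent of $\nu$ and $\eps$, with the following property. Set $c_k=c_*16^k\ell_{k+1}^4$. On $\{\Xi_1\le n\}$ there are complex random variables $A_k$, $k_1\le k\le n$, such that:
\begin{itemize}
\item[(a)] $|A_k-\eps M_k^{-3/2}Z_k|\le Cnq^k\eps M_k^{-3/2}+C^k\ell_{k+1}^4$.
\item[(b)] If $k<n$ and $A_{k+1}$ is $(k+1)$-admissible, then
\[
\big|A_k-\eps M_k^{-3/2}Z_k-c_k\Phi(A_{k+1})\big|\le Cq^k\big(n\eps M_k^{-3/2}+|c_k\Phi(A_{k+1})|\big).
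\]
\item[(c)] If $k\le n-2$ and $A_k$ is $k$-admissible with $|A_k|\le\ell_k^{39}$, then
\[
|\cO_k(u(t_k))-A_k|\le C\ell_k^{1/8}|A_k| .
\]
\end{itemize}
\end{prp}

We postpone the proof to Section \ref{s:it}. By \eqref{r}, a $(k+1)$-admissible number satisfies
\begin{equation}\label{Phi}
\ell_k^{1/20}\le\ell_k^{410/r}\le|\Phi(A_{k+1})|\le1 .
\end{equation}

\subsection{Proofs of the main results}
We first show that the noise creates a random angle. Let $\mathcal A$ be the event that $\Xi_1\le n$ and $A_{n-1}$ is $(n-1)$-admissible.

\begin{lem}\label{start}
As $\eps\to0$ we have $\bP(\mathcal A)\to1$, uniformly in $\nu\le\eps$. Moreover,
\[
\lim_{\beta\to0}\ \limsup_{\eps\to0}\ \sup_{\nu\le\eps}\ \sup_{|I|\le\beta}\ \bP\big(\mathcal A\cap\{\vartheta(A_{n-1})\in I\}\big)=0,
\]
where $I$ ranges over arcs of the circle.
\end{lem}

\begin{proof}
By Brownian scaling and since $x_n\to0$, the pair $(Z_n,Z_{n-1})$ converges in law to
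\[
(Z,Z')=\frac\gamma\lambda\Big(\int_0^\infty e^{-\lambda\tau}db(\tau),\ r^{-1/2}\int_0^\infty e^{-\lambda\tau/r}db(\tau)\Big),\qquad b=S[B](0).
\]
By \eqref{nd}, $b$ is a nonzero, possibly degenerate, planar Brownian motion. The four exponents $\lambda,\bar\lambda,\lambda/r,\bar\lambda/r$ are distinct. So no nonzero real linear functional of $(Z,Z')$ has zero variance, and $(Z,Z')$ has a density on $\mathbb C^2$.

By (a) and \eqref{n}, $A_n=\eps M_n^{-3/2}(Z_n+o(1))$. In particular, $A_n$ is $n$-admissible with probability tending to one. Put
\[
p_1=\eps M_{n-1}^{-3/2},\qquad p_2=c_{n-1}\Phi(\eps M_n^{-3/2}),\qquad p=p_1+|p_2| .
\]
Then (b) gives $A_{n-1}=p_1Z_{n-1}+p_2\Phi(Z_n)+o(p)$ in probability.

Take any sequence of parameters with $\eps\to0$. Along a subsequence, $(p_1,p_2)/p$ converges to some $(\pi_1,\pi_2)\ne0$, and $A_{n-1}/p$ converges in law to $X=\pi_1Z'+\pi_2\Phi(Z)$. If $\pi_1\ne0$, then $X$ has a density. If $\pi_1=0$, then $\vartheta(X)=\vartheta(\pi_2)-\vartheta(Z)$. In both cases $X\ne0$ almost surely and $\vartheta(X)$ has no atoms.

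Consequently $p/n\le|A_{n-1}|\le np$ with probability tending to one. This implies admissibility, since $|\Phi(\eps M_n^{-3/2})|\ge\ell_{n-1}^{1/20}$ for large $n$. It also follows that $\bP(\vartheta(A_{n-1})\in I)\to0$ along the subsequence, for any arcs $I$ whose lengths tend to zero. The sequence was arbitrary, so both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_1\le k\le n-2$. Then $\eps n\le\ell_n^3\le\ell_k^{300}$ and $|Z_k|\lesssim nM_k^{1/2}$, so the noise terms in (b) are $O(\ell_k^{300})$. If $A_{k+1}$ is $(k+1)$-admissible, (b) and \eqref{Phi} give
\[
A_k=c_k\Phi(A_{k+1})\big(1+O(q^k)\big).
\]
After increasing $k_1$, this shows that $A_k$ is $k$-admissible and $|A_k|\le\ell_k^{39}$. By downward induction, on $\mathcal A$ this holds for all $k_1\le k\le n-2$, and
\[
\vartheta(A_k)=-\vartheta(A_{k+1})+\vartheta(c_k)+O(q^k).
\]
The errors are summable. Using (c), we obtain on $\mathcal A$
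\begin{equation}\label{angle}
|\cO_k(u(t_k))|\ge\ell_k^{42},\qquad \vartheta\big(\cO_k(u(t_k))\big)=\pm\vartheta(A_{n-1})+\theta_{k,n}+O(q^k),
\end{equation}
where the sign and $\theta_{k,n}$ are deterministic.

Given $\kappa$, choose $\beta$ so that the upper limit in Lemma \ref{start} is at most $\kappa$. Fix $k$ so large that $t_k<T$ and the error in \eqref{angle} is at most $\beta/4$. The map $\vartheta$ is uniformly continuous on $\{|A|\ge\ell_k^{42}\}$, and $\cO_k$ is bounded. So there is $\varrho>0$ such that, for every $v$, on $\mathcal A\cap\{\|u(t_k)-v\|_{L^2}\le\varrho\}$ the angle of $\cO_k(u(t_k))$ lies in a deterministic arc of length $\beta/2$. Then $\vartheta(A_{n-1})$ lies in a deterministic arc of length $\beta$. This proves \eqref{unpred} with $t=t_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
By \eqref{apriori}, with probability tending to one, $u-\eps B$ is uniformly bounded in $L^\infty(0,T;W^{1,p})$ for each $p<\infty$ and uniformly Lipschitz in time with values in $H^{-1}$. This gives tightness. Strong convergence in $C([0,T];L^2)$ allows us to pass to the limit in the equation. The limits belong to $L^\infty(0,T;C^\alpha)$ with $\alpha>1/3$, so they conserve energy. Finally, \eqref{unpred} and the portmanteau theorem bound the mass of any atom by $\kappa$, and $\kappa$ is arbitrary.
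\end{proof}

\begin{proof}[Proof of Proposition \ref{det}]
Let $N=\log r/\log10$ and $\bar u=e^{\nu t\Delta}\sum_{d_j\ge\nu^{1/4}}V_j$. The omitted vortices have $L^2$ norm $O(e^{-c\nu^{-1/2}})$. Each $e^{\nu t\Delta}V_j$ is a circular flow on $\R^2$, so its nonlinear term is a gradient. The cross terms are $O(e^{-c\nu^{-1/2}})$ by the decay of the heat kernel. Moreover,
\[
\|\nabla\bar u(t)\|_{L^\infty}\lesssim\sum_jM_j\min\big(1,\ell_j^2/(\nu t)\big)\lesssim|\log(\nu t)|^N .
\]
The energy estimate for $u-\bar u-\eps B$ yields
\[
\sup_{t\le T}\|u-\bar u-\eps B\|_{L^2}\le C_{T,\Xi_T}\,e^{C_T|\log\nu|^N}\big(\eps+e^{-c\nu^{-1/2}}\big)\to0 .
\]
Since $\bar u\to u_0$ in $C([0,T];L^2)$, the claim follows.
\end{proof}

\section{One vortex in an external field}\label{s:one}

This section is deterministic. Let $e$ be a divergence free field, bounded on bounded time intervals, and let $\varpi$ solve
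\begin{equation}\label{one}
\partial_\tau\varpi+(K*\varpi+e)\cdot\nabla\varpi=\mu\Delta\varpi\quad\text{on }\R^2,\qquad\varpi(0)=\zeta .
\end{equation}
For $e=0$ the solution is $\zeta_\mu=e^{\mu\tau\Delta}\zeta$, with velocity $V_\mu$. We define
\[
w=\varpi-\zeta_\mu,\qquad a(\tau)=\sup_{s\le\tau}\|w(s)\|,\qquad g(\tau)=-\langle e(\tau)\cdot\nabla\zeta,\chi\rangle .
\]
We always have $a\le2\|\zeta\|$ and $|J(\varpi)|\lesssim1$. The perturbation solves
\begin{equation}\label{w}
\partial_\tau w+(K*\varpi+e)\cdot\nabla w-\mu\Delta w=-(K*w+e)\cdot\nabla\zeta_\mu .
\end{equation}

\begin{lem}\label{resp}
There are $\eta,c>0$ such that the following holds for all small $\ell$. Let $T=60\sigma^{-1}\log(1/\ell)$ and $0<\mu\le\ell^{3/2}$. Let $G$ be a disc centered at $0$ of radius at least $\ell^{-1/2}$. Suppose that $g=g_0+g_1$, that
\[
A=\int_0^Te^{-\lambda\tau}g_0\,d\tau\quad\text{satisfies}\quad \ell^{41}\le\delta:=|A|\le\ell^3,
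\]
and that on $[0,T]$
\begin{equation}\label{hyp}
\begin{gathered}
\|e\|_{L^\infty}\le\ell^{-1},\qquad\|\varpi\|_{L^1(G^c)}\le\ell^{100},\qquad E:=\|e\|_{L^\infty(G)}\le\delta\ell^{-9/8}+\ell^{7/8}a,\\
|g_0|\le\delta\ell^{-1/8},\qquad|g_1|\le\ell^{15/8}a .
\end{gathered}
\end{equation}
Put $\alpha(\tau)=\delta e^{\sigma\tau}$. Then
\begin{gather}
\|w-(\Omega^A-\zeta)\|\le Y:=\delta\ell^{-5/4}e^{\sigma\tau/3}+\ell^{1/8}\alpha\qquad\text{as long as }\alpha\le\eta,\label{shadow}\\
a(\tau)\lesssim\min(1,\alpha^{1/3})\qquad\text{for all }\tau\ge0,\label{abound}\\
\int_0^\infty e^{-\lambda\tau/r}J(\varpi)\,d\tau=\Phi(A)\Big(\hat\jmath(\lambda/r)+O\big(|\log\ell|^{-c}\big)\Big).\label{signal}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: two inequalities.} Let $W=\Omega^A-\zeta$ and $\xi=w-W$, and consider times with $\alpha\le1$. Then $\|W\|_{C^2}\lesssim\alpha$ and $W$ is supported in a fixed disc. The difference $\zeta_\mu-\zeta$ and its derivatives are $O(\mu\tau)$ in $\|\cdot\|$. Outside $G$, the function $\zeta_\mu$ and its gradient are $O(\ell^{100})$ in $\|\cdot\|$. We have
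\[
\partial_\tau\xi+(K*\varpi+e)\cdot\nabla\xi-\mu\Delta\xi=-(K*\xi+e)\cdot\nabla(\zeta_\mu+W)+O(\mu(1+\tau)\alpha),
\]
with the error measured in $\|\cdot\|$. Cutting off $K$ near its singularity gives $\|K*\xi\|_{L^\infty}\le\kappa\|\xi\|+C_\kappa|\xi|_*$ for every $\kappa>0$. We take $\kappa$ small. The $L^1$ and $L^\infty$ estimates for the left hand side and Gronwall's lemma yield
\begin{equation}\label{strong}
\|\xi(\tau)\|\lesssim\delta e^{\sigma\tau/4}+\int_0^\tau e^{\sigma(\tau-s)/4}\big(|\xi|_*+E+\mu(1+s)\alpha+\ell^{99}\big)\,ds .
\end{equation}

Next we write the same equation as $\partial_\tau\xi=L\xi-e\cdot\nabla\zeta+R$, where
\[
R=\mu\Delta w-(V_\mu-V)\cdot\nabla w-(K*w+e)\cdot\nabla(\zeta_\mu-\zeta)-(e+K*\xi)\cdot\nabla w-(K*W)\cdot\nabla\xi .
\]
Moving the derivatives to the test function, we find
\[
|R|_*\lesssim\mu(1+\tau)(\|w\|+E)+(E+\|\xi\|)\|w\|+\alpha\|\xi\|+\ell^{99}.
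\]
We test with $e^{(\tau-s)L^*}\varphi$ and use (V1). By \eqref{OA}, $\xi(0)=-2\re(Af)+O(\delta^2)$. The leading part of $\xi(0)$ and the source $-e\cdot\nabla\zeta$ therefore contribute to the unstable mode the amount
\[
e^{\lambda\tau}\Big(-A+\int_0^\tau e^{-\lambda s}g\,ds\Big)=-\int_\tau^Te^{\lambda(\tau-s)}g_0\,ds+\int_0^\tau e^{\lambda(\tau-s)}g_1\,ds .
\]
This cancellation is the reason for the definition of $A$. We conclude that
\begin{equation}\label{weak}
|\xi(\tau)|_*\lesssim\delta\ell^{-1/8}+\delta\alpha+\int_0^\tau e^{\sigma(\tau-s)/4}E\,ds+\int_0^\tau e^{\sigma(\tau-s)}\big(|g_1|+|R|_*\big)\,ds .
\end{equation}

\emph{Step 2: bootstrap.} Suppose that $\|\xi\|\le Y$ on $[0,\tau]$ and that $\alpha(\tau)\le\eta$. Write $Y_1=\delta\ell^{-5/4}e^{\sigma\tau/3}$. Then $a\lesssim Y+\alpha$ and $E\lesssim\ell^{1/8}Y$. Hence
\[
|g_1|+|R|_*\lesssim\ell^{3/2}(1+s)(Y_1+\alpha)+Y_1^2+Y_1\alpha+\ell^{1/8}\alpha^2+\ell^{99}.
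\]
Integrated against $e^{\sigma(\tau-s)}$, these five terms are bounded, up to constants, by
\[
\ell^{1/4}\alpha,\qquad\delta\ell^{-5/2}\alpha\le\ell^{1/2}\alpha,\qquad\eta Y_1,\qquad\eta\ell^{1/8}\alpha,\qquad\ell^{58}\alpha .
\]
The function $Y$ grows at least at the rate $\sigma/3>\sigma/4$. So \eqref{weak} gives $|\xi|_*\lesssim(\eta+\ell^{1/8})Y$, and \eqref{strong} gives the same bound for $\|\xi\|$. For $\eta$ and $\ell$ small this improves the assumption, and \eqref{shadow} follows by continuity.

Since $\delta\le\ell^3$, we have $Y\lesssim\ell^{1/8}\alpha^{1/3}$ when $\alpha\le\eta$. This proves \eqref{abound}. As $J$ vanishes on radial functions, we also get
\begin{equation}\label{J1}
|J(\varpi)-J(\Omega^A)|\lesssim\|\xi\|+\mu\tau\alpha\lesssim\ell^{1/8}\alpha^{1/3}\qquad\text{when }\alpha\le\eta .
\end{equation}

\emph{Step 3: saturation.} Let $U=K*\Omega^A$ and $v=K*\varpi-U$. At the time when $\alpha=\eta$, the function $\varpi-\Omega^A$ has mean zero, norm $O(\ell^{1/8})$ and first absolute moment $O(\ell^{-2})$. Plancherel's theorem gives $\|v\|_{L^2}^2\lesssim\ell^{1/4}|\log\ell|$ at that time.

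The field $K*\varpi$ solves the Navier--Stokes equations with viscosity $\mu$ and force $-\varpi e^\perp$. By \eqref{hyp}, this force is $O(\ell^{7/8})$ in $L^2$. Therefore
\[
\frac d{d\tau}\|v\|_{L^2}^2\le(2\|\nabla U\|_{L^\infty}+1)\|v\|_{L^2}^2+C\ell^{3/2}.
\]
Let $\tau'=\tau_A+c'\log|\log\ell|$ with $c'>0$ small. Then $\tau'\le T$, and by (V3) the Gronwall factor up to time $\tau'$ is at most $\exp(C|\log\ell|^{1/2})$. So from the time when $\alpha=\eta$ until $\tau'$ we have
\begin{equation}\label{J2}
|J(\varpi)-J(\Omega^A)|\lesssim\|v\|_{L^2}\lesssim\ell^{1/10}.
\end{equation}
After $\tau'$ we use only that $J(\varpi)$ and $J(\Omega^A)$ are bounded. These times contribute $O(e^{-\sigma\tau'/r})=O(\delta^{1/r}|\log\ell|^{-c'\sigma/r})$ to the Laplace transforms. Negative times contribute $O(\delta)$ to the integral in \eqref{OA}. Since $r>3$, the errors \eqref{J1} and \eqref{J2} contribute $O(\ell^{1/10}\delta^{1/r})$. This proves \eqref{signal}.
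\end{proof}

\section{The main iteration -- proof of Proposition \ref{iter}}\label{s:it}

Fix $k$ with $k_1\le k\le n$, where $k_1$ is large, and let $t\le T_k$. We call a quantity \emph{negligible} if it is $O(\ell_k^m)$ for every $m$. The number $q<1$ is increased finitely many times below.

Put $v_j=K*\omega_j$. The rescaled vorticity $\varpi_j(\tau,y)=M_j^{-1}\omega_j(\tau/M_j,x_j+\ell_jy)$ solves \eqref{one} with
\[
\mu_j=\frac\nu{M_j\ell_j^2},\qquad e_j(\tau,y)=\frac{(u-v_j)(\tau/M_j,\,x_j+\ell_jy)}{M_j\ell_j}.
\]
Let $a_j$ be the corresponding function $a$, and let $m_j(t)=M_j\ell_j^2a_j(M_jt)$. Thus $m_j$ bounds the $L^1$ distance from $\omega_j$ to the radial function $\bar\omega_j=e^{\nu t\Delta}\omega_j(0)$. With $D_j=\{|x-x_j|<d_j/10\}$, we set
\[
H(t)=\max_{j\le k+1}\ \sup_{s\le t}\|(u-v_j)(s)\|_{L^\infty(D_j)},\qquad I(t)=M_{k+1}\ell_{k+1}^2\int_0^tm_{k+1}\,ds .
\]
Note that $I\le C^k\ell_{k+1}^4$.

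\subsection{Confinement}
By \eqref{apriori}, a diffusion with drift $u$ and diffusivity $\nu$ moves farther than $CT_k$ before time $T_k$ with probability $O(e^{-cT_k/\nu})$. This is negligible, because $\nu\le\ell_k^{7/2}$. So for $j\le k+1$, both $\omega_j$ and $\bar\omega_j$ have negligible $L^1$ norm outside the disc of radius $2\ell_j+CT_k$ about $x_j$. This disc lies in $D_j$, since $T_k\ll d_k$. The velocity induced by the parts outside it is negligible in $L^\infty$.

For the remaining vortices and for the noise, \eqref{uj} and \eqref{apriori} give
\begin{equation}\label{deep}
\sum_{j\ge k+2}\|u_j\|_{L^\infty}\le\ell_{k+1}^9,\qquad\|u_*\|_{L^\infty}\lesssim\eps n .
\end{equation}
Nothing else is used about the velocities of the vortices with $j\ge k+2$.

\subsection{The larger vortices}Let $j\le k$. The field $K_\T*\bar\omega_j$ is the periodization of $e^{\nu t\Delta}V_j$. Hence, up to negligible fields,
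\begin{equation}\label{far}
|\nabla^iu_j|\lesssim m_jd_j^{-1-i}\ \text{ on }D_{j'}\ (j'\ne j),\qquad|\nabla^i(u_j-v_j)|\lesssim m_j\ \text{ on }D_j,
\end{equation}
for $i=0,1$. Now let $j<k$. Equation \eqref{w} and Gronwall's lemma give
\[
m_j(t)\lesssim M_j\ell_j\,e^{C_0M_jt}\,tH(t)+\text{negligible}.
\]
By \eqref{r}, $C_0M_jT_k\le600\,C_0\,10^j/(\sigma r)\le10^j/2$. So $e^{C_0M_jt}\le\ell_j^{-1/2}$, and
\begin{equation}\label{outer}
\sum_{j<k}m_jd_j^{-2}\lesssim tH+\text{negligible}.
\end{equation}

\subsection{The far field of vortex $k+1$}
Let $\varphi$ be harmonic in $D_{k+1}$ and supported in the concentric disc of twice the radius, with $\|\varphi\|_{C^3}\le C^k$. The mean value property gives $\langle\omega_{k+1}(0),\varphi\rangle=0$. The viscous term $\nu\langle\omega_{k+1},\Delta\varphi\rangle$ is negligible. Since $C^kM_{k+1}\ell_{k+1}^2\le1$, the equation for $\omega_{k+1}$ yields
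\begin{equation}\label{Q}
\langle\omega_{k+1}(t),\varphi\rangle=\int_0^t\cQ_\varphi(\omega_{k+1})\,ds+O(tH)+\text{negligible}.
\end{equation}
Let $D'$ be the disc of radius $CT_k$ about $x_{k+1}$ to which $\omega_{k+1}$ is confined. Since $\cQ_\varphi(\bar\omega_{k+1})=0$, any $\varphi$ with $|\nabla^2\varphi|\le C^k$ satisfies
\begin{equation}\label{Qb}
\int_0^t|\cQ_\varphi(\omega_{k+1})|\,ds\lesssim\|\nabla^2\varphi\|_{L^\infty(D')}\,I(t)+\text{negligible}.
\end{equation}
We apply \eqref{Q} and \eqref{Qb} to cut-off versions of $K_\T(x-\cdot)$, of $(K_\T-K)(x-\cdot)$, and of their derivatives. Up to negligible fields, and for $i\le2$, this gives
\begin{equation}\label{send}
|\nabla^iu_{k+1}|\lesssim d_k^{-3-i}I+tH\ \text{ on }D_j\ (j\le k),\qquad|u_{k+1}-v_{k+1}|\lesssim I+tH\ \text{ on }D_{k+1}.
\end{equation}
We add \eqref{deep}, \eqref{far}, \eqref{outer} and \eqref{send}, and absorb $tH\le T_kH$. The result is
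\begin{equation}\label{H}
H\lesssim\eps n+\ell_{k+1}^9+d_k^{-1}m_k+d_k^{-3}I .
\end{equation}

We also need the leading term of the strain at $x_k$. We have $K_1-iK_2=(2\pi iz)^{-1}$. So the relevant test function equals $-(2\pi i)^{-1}(x_k-z)^{-2}$ on $D_{k+1}$, up to a term bounded in $C^2$. On $D'$ its Hessian differs from that of $c_0d_k^{-4}z^2$ by $O(d_k^{-5}T_k+1)=O(q^kd_k^{-4})$, where $c_0\ne0$ is an absolute constant. We apply \eqref{Qb} to the difference of the two functions. The smooth part of $u_{k+1}$ near $x_k$ therefore has strain
\begin{equation}\label{strain}
c_0\,\Sigma(t)+O\big(q^kd_k^{-4}I+tH\big)+\text{negligible},\qquad\Sigma(t):=16^kM_{k+1}^2\ell_{k+1}^4\int_0^tJ\big(\varpi_{k+1}(M_{k+1}s)\big)\,ds .
\end{equation}

\subsection{The forcing of vortex $k$}
Let $g$ be the function of Section \ref{s:one} for $\varpi_k$. By (V2), a part $h$ of $u-v_k$ contributes to $M_kg$ at most $C\ell_k^{-1}$ times its oscillation on $\{|x-x_k|\le2\ell_k\}$. If $h$ is smooth, it contributes $\gamma S[h](x_k)+O(\ell_k\sup|\nabla^2h|)$.

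We use the second statement for $\eps B$ and $u_{k+1}$, and the first for all other parts. By \eqref{apriori}, the field $u_*-\eps B$ is log-Lipschitz with constant $O(\eps nt)$, so it contributes $O(10^k\eps nt)$. Together with \eqref{deep}--\eqref{outer} and \eqref{send}--\eqref{strain}, this gives
\[
\big|M_kg(M_kt)-\gamma\eps S[B(t)](x_k)-\gamma c_0\Sigma(t)\big|\le C\mathcal E(t)+Cd_k^{-2}m_k(t),
\]
where
\[
\mathcal E(t)=\eps n(10^kt+\ell_k)+\ell_{k+1}^8+q^kd_k^{-4}I(t).
\]
Truncate the complex number inside the modulus radially at the level $C\mathcal E$. This produces a splitting $g=g_0+g_1$ with
\begin{equation}\label{split}
\big|M_kg_0(M_kt)-\gamma\eps S[B(t)](x_k)-\gamma c_0\Sigma(t)\big|\le C\mathcal E(t),\qquad|g_1|\le Cd_k^{-2}\ell_k^2a_k .
\end{equation}
We define
\[
A_k=\int_0^{M_kT_k}e^{-\lambda\tau}g_0\,d\tau=\int_0^{T_k}e^{-\lambda M_kt}M_kg_0(M_kt)\,dt .
\]

\emph{If $A_k$ is $k$-admissible, Lemma \ref{resp} applies to $\varpi_k$, with $\ell=\ell_k$ and $A=A_k$.} Indeed, $M_kT_k=T$, and $\mu_k\le\ell_k^{3/2}$ by \eqref{n}. Take for $G$ the rescaled disc $D_k$. The first two bounds in \eqref{hyp} follow from \eqref{apriori}, \eqref{uj} and the confinement. From \eqref{H} and \eqref{split} we get
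\[
E\le C^k\big(\ell_k^{-1}(\eps n+\ell_{k+1}^4)+\ell_ka_k\big),\qquad|g_0|\le C^k(\eps n+\ell_{k+1}^4),\qquad|g_1|\le C^k\ell_k^2a_k .
\]
Admissibility says that $\eps n+\ell_{k+1}^4\le\delta\ell_k^{-1/10}$. This gives the remaining three bounds for large $k$.

\subsection{Conclusion}
We integrate \eqref{split} against $e^{-\lambda M_kt}$. The term with $B$ gives exactly $\eps M_k^{-3/2}Z_k$. The first term of $\mathcal E$ gives
\[
O\big(\eps n(10^kM_k^{-2}+\ell_kM_k^{-1})\big)=O\big(nq^k\eps M_k^{-3/2}\big),
\]
because $10/\sqrt r<1$. All other terms are at most $C^k\ell_{k+1}^4$. This proves (a).

For (b), we apply Lemma \ref{resp} to $\varpi_{k+1}$, which is allowed by the previous subsection with $k+1$ in place of $k$. Extending the integral of $\Sigma$ beyond $T_k$ costs at most $C^k\ell_{k+1}^4e^{-\sigma M_kT_k}=C^k\ell_{k+1}^{10}$. By Fubini's theorem and \eqref{signal},
\[
\gamma c_0\int_0^\infty e^{-\lambda M_kt}\Sigma(t)\,dt=\frac{\gamma c_0r}\lambda16^k\ell_{k+1}^4\int_0^\infty e^{-\lambda\tau/r}J(\varpi_{k+1})\,d\tau=c_k\Phi(A_{k+1})\big(1+O(q^k)\big).
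\]
Here $c_*=\gamma c_0r\lambda^{-1}\hat\jmath(\lambda/r)$, which is nonzero by \eqref{r}. Similarly, \eqref{abound} and $r>3$ give
\[
\int_0^{T_k}e^{-\sigma M_kt}d_k^{-4}I(t)\,dt\lesssim16^k\ell_{k+1}^4\int_0^\infty e^{-\sigma\tau/r}a_{k+1}(\tau)\,d\tau\lesssim|c_k\Phi(A_{k+1})| .
\]
Finally, $\ell_{k+1}^8\le q^k|c_k\Phi(A_{k+1})|$ by \eqref{Phi}. This proves (b).

For (c), let $\varphi$ be $\bar z^2$ times a radial cut-off which equals $1$ on $\{|y|\le2\}$. Define
\[
\cO_k(u)=\frac{e^{-\lambda M_kt_k}}{M_k\ell_k^2\,\langle f,\bar z^2\rangle}\int_{\T^2}\curl u(x)\,\varphi\Big(\frac{x-x_k}{\ell_k}\Big)\,dx .
\]
This is a bounded linear functional on $L^2$. At $\tau=M_kt_k$ we have $e^{\sigma\tau}=\ell_k^{-30}$. So $\ell_k^{11}\le\alpha\le\ell_k^9$ and $Y\lesssim\ell_k^{1/8}\alpha$. The function $\varphi$ annihilates $\bar f$ and all radial functions. By \eqref{shadow} and \eqref{OA},
\[
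\langle\varpi_k(\tau),\varphi\rangle=A_ke^{\lambda\tau}\langle f,\bar z^2\rangle+O(\ell_k^{1/8}\alpha).
\]
In the same units, $\omega_*$ contributes $O(\eps n)=O(\ell_k^{300})$. The vortices with $j\ge k+2$ contribute $O(\ell_k^{190})$, by their $L^1$ norms. The other vortices and the periodic copies contribute a negligible amount, by confinement. This proves (c) and completes the proof of Proposition \ref{iter}. \qed

\appendix
\section{Proof of Proposition \ref{vortex}}\label{s:A}

\subsection*{The profile}
Let $\zeta$ be the convolution of $3\cdot\mathbf 1_{\{|x|<1\}}-\mathbf 1_{\{|x|<\sqrt3\}}$ with a radially decreasing mollifier of small width $h$. Then $\int\zeta=0$, and $V=\Lambda(\rho)x^\perp$ is supported in $\{|x|<2\}$. We have $\zeta'\le0$ near $\rho=1$, $\zeta'\ge0$ near $\rho=\sqrt3$, and $\zeta'=0$ elsewhere. As $h\to0$, the measures $\zeta'd\rho$ converge weakly to $-3\delta_1+\delta_{\sqrt3}$. The angular velocity $\Lambda$ converges uniformly to a function with values $1$ at $\rho=1$ and $0$ at $\rho=\sqrt3$.

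\subsection*{The unstable eigenvalues}
Both $L$ and $L^*$ preserve angular modes and vanish on radial functions. Let $m\ge1$ and $\im c>0$. The number $-imc$ is an eigenvalue of $L$ in the mode $e^{im\theta}$, or of $L^*$ in the mode $e^{-im\theta}$, exactly when Rayleigh's equation
\begin{equation}\label{ray}
\psi''+\frac{\psi'}\rho-\frac{m^2}{\rho^2}\psi=\frac{\zeta'\psi}{\rho(\Lambda-c)}
\end{equation}
has a nonzero solution which is regular at $0$ and decays at infinity. The eigenfunctions are, respectively,
\begin{equation}\label{eig}
\frac{\zeta'\psi}{\rho(\Lambda-c)}\,e^{im\theta}\qquad\text{and}\qquad\frac\psi{\Lambda-c}\,e^{-im\theta}.
\end{equation}
Negative $m$ give the complex conjugates.

For $m=1$ the regular solution of \eqref{ray} is $\rho(\Lambda-c)$, which does not decay. So there is no unstable eigenvalue.

Let $m\ge3$, put $s=\log\rho$, and let $\mathcal D=\int(|\partial_s\psi|^2+m^2|\psi|^2)\,ds$. Testing \eqref{ray} with $\bar\psi$ gives $\mathcal D=-\int\zeta'|\psi|^2(\Lambda-c)^{-1}d\rho$. The imaginary part shows that $\int\zeta'|\psi|^2|\Lambda-c|^{-2}d\rho=0$. Since $-\zeta'(\Lambda-\frac14)\ge0$ for small $h$, the real part becomes
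\[
\mathcal D=\int|\zeta'|\,|\Lambda-\tfrac14|\,\frac{|\psi|^2}{|\Lambda-c|^2}\,d\rho .
\]
The Cauchy--Schwarz inequality applied to the first formula for $\mathcal D$ then yields $\mathcal D\le\int|\psi|^2d\pi$, where $d\pi=|\zeta'|\,|\Lambda-\frac14|^{-1}d\rho$. As $h\to0$, $\pi$ converges to $4\delta_1+4\delta_{\sqrt3}$. The Green function of $-\partial_s^2+9$ is $\frac16e^{-3|s-s'|}$, so Schur's test gives
\[
\int|\psi|^2d\pi\le\Big(\tfrac23\big(1+3^{-3/2}\big)+o(1)\Big)\mathcal D .
\]
The constant is less than $1$ for small $h$, uniformly in $m\ge3$. Hence $\psi=0$.

For $m=2$, let $\psi$ be the solution of \eqref{ray} equal to $\rho^2$ near $0$. Let $F_h(c)$ be its coefficient of $\rho^2$ for large $\rho$. The function $F_h$ is holomorphic in $\im c>0$ and tends to $1$ as $|c|\to\infty$, uniformly in $h$. By the Volterra form of \eqref{ray}, it converges locally uniformly as $h\to0$. In the limit, $\partial_s\psi$ jumps by $-3\psi/(1-c)$ at $\rho=1$ and by $-\psi/c$ at $\rho=\sqrt3$. This gives
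\[
F_0(c)=-\frac{(c-\frac14)^2+\frac1{48}}{c(1-c)} .
\]
By Hurwitz's theorem, for small $h$ the function $F_h$ has exactly one zero $c$ in $\im c\ge\frac1{40}$, and it is close to $\frac14+\frac i{\sqrt{48}}$. So $\lambda=-2ic$ is close to $\frac1{\sqrt{12}}-\frac i2$. Apart from $\lambda$ and $\bar\lambda$, no eigenvalue has real part at least $\frac1{20}$, and $\frac1{20}<\frac\sigma4$.

The pairing of the two functions \eqref{eig} is $2\pi\int\zeta'\psi^2(\Lambda-c)^{-2}d\rho$. For $h=0$ we have $\psi(1)=1$ and $\psi(\sqrt3)=\frac{1-3c}{1-c}$, and the integral equals $-6(1-c)^{-2}\ne0$. We fix a small $h$. Then $\lambda$ is algebraically simple, and we take for $f$ and $\chi$ the functions \eqref{eig}, normalized by $\langle f,\chi\rangle=1$.

\subsection*{Proof of (V1) and (V2)}
The operator $V\cdot\nabla$ generates a strongly continuous group on $C^2_b$. The group grows polynomially, since the flow is a differential rotation of a disc. The second term of $L^*$ is compact on $C^2_b$. A compact perturbation does not change the essential growth bound. So, apart from a remainder $O(e^{\sigma\tau/4})$, the semigroup $e^{\tau L^*}$ is given by its eigenvalues with real part at least $\frac1{20}$; see \cite[Proposition IV.2.12 and Theorem V.3.1]{EN00}. This is (V1).

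For $\rho\ge2$ we have $\psi=-(8\pi)^{-1}\langle f,\bar z^2\rangle\rho^{-2}$. This cannot vanish, by uniqueness for \eqref{ray}. Constant fields and rigid rotations contribute nothing to $\langle h\cdot\nabla\zeta,\chi\rangle$, by angular orthogonality. For $h=\nabla^\perp\re(pz^2)$ we have $S[h]=-2ip$, and the $e^{2i\theta}$ component of $-h\cdot\nabla\zeta$ is $ip\rho\zeta'e^{2i\theta}$. By \eqref{eig}, its pairing with $\chi$ is a nonzero multiple of $p\langle f,\bar z^2\rangle$. This is (V2).

\subsection*{Proof of (V3)}
Following \cite{Gr00}, we look for
\[
\Omega^N=\zeta+\sum_{1\le i+i'\le N}e^{(i\lambda+i'\bar\lambda)\tau}W_{ii'},\qquad W_{10}=f,\quad W_{01}=\bar f,
\]
where $i,i'\ge0$ are integers. For $i+i'\ge2$, the coefficient $W_{ii'}$ must solve an equation for the operator $i\lambda+i'\bar\lambda-L$, whose right hand side is quadratic in earlier coefficients. On each angular mode, this operator is a compact perturbation of an invertible multiplication operator. It is injective, since $(i+i')\sigma\ge2\sigma$. By the Fredholm alternative we obtain smooth, mean zero coefficients supported in the support of $\nabla\zeta$. The velocity of $\Omega^N$ then solves the Euler equations with an error $O(e^{(N+1)\sigma\tau})$ in $H^6$.

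Let $v$ be the difference between this velocity and the exact solution which agrees with it at time $-m$. For $\tau\le\tau_N$ the standard energy estimate reads
\[
\frac d{d\tau}\|v\|_{H^6}\le C(1+\|v\|_{H^6})\|v\|_{H^6}+C_Ne^{(N+1)\sigma\tau},
\]
with $C$ independent of $N$. If $N\sigma>2C$, this gives $\|v\|_{H^6}\lesssim e^{(N+1)\sigma\tau}$ on a half-line independent of $m$. Letting $m\to\infty$ along a subsequence, we obtain an ancient solution $\Omega$ with the stated expansion. Its support stays bounded as $\tau\to-\infty$, because $V$ is tangent to circles and $K*\Omega-V=O(e^{\sigma\tau})$. Global existence and the bound $\|\nabla K*\Omega\|_{L^\infty}\le Ce^{C\tau}$ are classical for compactly supported smooth vorticity in the plane \cite{MB02}. \qed

\end{document}
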